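\documentclass[prl,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tube}{\mathcal{T}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Diffusive memory time of the clock model in its intermediate phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground states of the two-dimensional $q$-state clock model are separated by an energy barrier proportional to the linear size $L$. Simulations have nevertheless suggested that, at intermediate temperatures, the memory time grows only as $L^z$ with $z\approx2$. We prove that $z=2$ for all large $q$, at every temperature between a constant times $q^{-2}$ and the transition temperature of the XY model. More precisely, the relaxation time of the observables that distinguish the ground states lies between $cL^2/(\log L)^2$ and $CL^2$. The lower end of this temperature window is optimal up to a constant factor. The magnetization vanishes throughout the window, and the Arrhenius law fails because of an emergent continuous symmetry, which we construct by a convergent sequence of changes of variables. The construction also shows that the discrete Gaussian model at high temperature relaxes in time $O(L^2)$, a bound previously known for its hierarchical version.
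\end{abstract}
\maketitle

\emph{Introduction --}
A self-correcting memory keeps information in contact with a thermal bath, without active error correction, for a time that diverges with its size~\cite{Brown}. Candidates are usually judged by the energy barrier $E_B$ between their ground states, through the Arrhenius law
\begin{equation}
\tau\sim\exp(E_B/T). \label{eq:Arr}
\end{equation}
The standard example is the Ising model on an $L\times L$ lattice. Its barrier is of order $L$, and at low temperature its memory time is indeed exponential in $L$~\cite{Thomas}.

Yoshida~\cite{Yoshida} argued that Eq.~(\ref{eq:Arr}) fails for the $q$-state clock model over a whole range of temperatures. The barrier is again of order $L$, yet his simulations gave $\tau\propto L^z$ with $z\approx2$. He offered a heuristic explanation based on percolation, and posed a proof of polynomial memory time as an open problem.

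The known rigorous results leave this problem open. Polynomial upper bounds hold for $q=2,3$ at the critical temperature, with exponents that are not sharp~\cite{LS,GL}. Masaoka, Soejima and Watanabe~\cite{MSW}, building on Gosset and Huang~\cite{GH}, showed that power-law correlations force a dynamical exponent of at least two. Bauerschmidt and Bodineau~\cite{BB} obtained relaxation time of order $L^2$ for the \emph{hierarchical} sine-Gordon and discrete Gaussian models. They identified convexity at large fields as the main obstacle to treating the ordinary lattice. To our knowledge, no polynomial upper bound was known anywhere in the intermediate phase of the clock model.

In this paper, we prove $\tau=O(L^2)$ for the usual nearest-neighbor clock model whenever $T$ exceeds a constant times $q^{-2}$. This is our main contribution. Together with a lower bound adapted from Refs.~\cite{GH,MSW}, it gives $z=2$ exactly.

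\medskip
\emph{Clock model --}
Let $\Lambda=(\Z/L\Z)^2$ with $L\ge3$, and let $E$ be its set of edges. Each site carries a spin $s_x\in\Z_q$, $q\geq2$, with angle $\theta_x=2\pi s_x/q$. The Hamiltonian, Gibbs state and magnetization are
\begin{equation}
H=-\sum_{xy\in E}\cos(\theta_x-\theta_y),\qquad \mu\propto e^{-\beta H},\qquad
m=\Big|L^{-2}\sum_x e^{i\theta_x}\Big|,
\end{equation}
where $\beta=1/T$. The rotation $R$, which adds one to every spin, permutes the $q$ ground states. We write $d$ for the sup-norm distance on the torus. The letters $c,C$ denote positive constants that may change from line to line and depend only on their subscripts.

For $q\ge5$, a massless phase is expected between the ordered and disordered phases~\cite{JKKN}. Fr\"ohlich and Spencer established such a phase for $\Z_q$ models with large $q$~\cite{FS}. We write $\beta_{KT}\in(0,\infty)$ for the transition point of the XY model ($q=\infty$). Its correlations decay exponentially if and only if $\beta<\beta_{KT}$~\cite{FS,vEL}.

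\medskip
\emph{Memory time --}
The bath is modeled by Metropolis dynamics. Each site proposes a uniformly random value at rate one, and accepts it with probability $\min(1,e^{-\beta\Delta H})$. Let $\mathcal E$ be the Dirichlet form. Let $P_x$ be the conditional expectation under $\mu$ given all spins except $s_x$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. Conditional probabilities of a single spin lie in $[e^{-8\beta}/q,1]$, so
\begin{equation}
q^{-1}\mathcal D(f)\le\mathcal E(f)\le e^{8\beta}\mathcal D(f),\qquad
\mathcal D(f)=\sum_x\|f-P_xf\|^2. \label{eq:compare}
\end{equation}
Here $\mathcal D$ is the form of the heat-bath dynamics, to which our results therefore also apply.

Call an observable $f$ \emph{charged} if $\sum_{j=0}^{q-1}f\circ R^j=0$. Every observable is the sum of a charged one and a rotation-invariant one, and the latter cannot tell which ground state was stored. We define the memory time as the longest relaxation time of a charged observable,
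\begin{equation}
\tau=\max_{f\ne0\ \text{charged}}\ \|f\|^2/\mathcal E(f).
\end{equation}
To see its operational meaning, let $p_t^s$ be the law at time $t$ started from $s$, and let $\bar p_t^s$ be its average over the $q$ rotations of $s$. Then
\begin{equation}
\tfrac12e^{-t/\tau}\le\max_s\|p_t^s-\bar p_t^s\|_{TV}\le\tfrac12(qe^{4\beta})^{L^2/2}e^{-t/\tau}. \label{eq:TV}
\end{equation}
For the first inequality, evaluate the slowest charged eigenfunction where its modulus is largest. For the second, note that the density of $p_0^s-\bar p_0^s$ is charged and has norm at most $\mu(s)^{-1/2}$. Thus $1/\tau$ is exactly the asymptotic rate at which the stored symbol is forgotten.

\begin{theorem}\label{thm:main}
There are absolute constants $c_0,C_0>0$ such that the following hold for every $q\geq2$.
\begin{enumerate}
\item[(a)] If $\beta\le c_0q^2$, then $\tau\le Cq^3L^2$ and $\mu(m^2)\le Cq/\sqrt{\log L}$.
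\item[(b)] If $\beta\ge\beta_{KT}$, then $\tau\ge c_\beta L^2/(\log L)^2$.
\item[(c)] If $\beta\ge C_0q^2$, then $\tau\ge e^{cL}$ for large $L$.
\end{enumerate}
In particular, $z=\lim_{L\to\infty}\log\tau/\log L=2$ throughout the window $\beta_{KT}\le\beta\le c_0q^2$.
\end{theorem}

The next three sections prove (a). We reduce the clock model to a height model, rewrite that model in continuous variables, and then remove the remaining trace of discreteness one length scale at a time. Parts (b) and (c) follow afterwards by known methods.

\medskip
\emph{Height model --}
Orient the edges, and put $(\nabla h)_e=h_y-h_x$ for $e=(x,y)$. Write $\one$ for a constant vector of ones. For $\sigma>0$ and $\xi\in\R^E$, consider the probability measure
\begin{equation}
\pi_\xi(h)\propto\exp\big(-|\nabla h-\xi|^2/2\sigma^2\big),\qquad h\in\Z^\Lambda/q\Z\one,
\end{equation}
where $|\cdot|$ is the Euclidean norm. This is the discrete Gaussian model with arbitrary shifts. Equilibrium fluctuations of such shifted models were studied in Ref.~\cite{GS}.

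\begin{theorem}\label{thm:height}
There is an absolute constant $\sigma_0$ with the following property. For all $\sigma\ge\sigma_0$, $q\ge1$, $L$ and $\xi$, and all bounded functions $f$ and $g_x$ such that $g_x$ does not depend on $h_x$,
\begin{equation}
\Var_{\pi_\xi}(f)\le C_\sigma q^2L^2\sum_x\pi_\xi\big(|f-g_x|^2\big). \label{eq:height}
\end{equation}
In particular, the heat-bath dynamics of $\pi_\xi$ has spectral gap at least $c_\sigma(qL)^{-2}$.
\end{theorem}

To connect this to the clock model, we write its edge weight as a mixture of Gaussians. Mixtures over the variance are a familiar tool~\cite{AHPS}. We instead fix the variance and mix over the center, which is possible because the identity is needed only at integers.

\begin{lemma}\label{lem:mix}
For every $\sigma>0$ there is $\epsilon>0$ with the following property. If $w:\Z\to(0,\infty)$ has period $q$ and all second differences of $\log w$ lie in $[-\epsilon,\epsilon]$, then there is a locally finite, $q$-periodic positive measure $\lambda$ on $\R$ such that
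\begin{equation}
w(u)=\int e^{-(u-\xi)^2/2\sigma^2}\lambda(d\xi)\qquad\text{for all }u\in\Z. \label{eq:mix}
\end{equation}
\end{lemma}

\begin{proof}
We use the solution of the strong Stieltjes moment problem~\cite{JTW}. It states that if all finite sections of the matrices $(a_{i+j})_{i,j\in\Z}$ and $(a_{i+j+1})_{i,j\in\Z}$ are positive definite, then $a_u=\int t^u\alpha(dt)$ for all $u\in\Z$, for some positive measure $\alpha$ on $(0,\infty)$.

Take $a_u=w(u)e^{u^2/2\sigma^2}$. A second difference of step $n$ is a sum of $n^2$ second differences of step one. Hence, for $b=0,1$,
\[
\frac{a_{i+j+b}}{\sqrt{a_{2i+b}\,a_{2j+b}}}
=\exp\Big(-\frac{(i-j)^2}{2}(\sigma^{-2}+\epsilon_{ij})\Big),\qquad|\epsilon_{ij}|\le\epsilon.
\]
With $\epsilon_{ij}=0$ this is a Toeplitz matrix. By Poisson summation, its symbol is at least some $c_\sigma>0$. The $\epsilon_{ij}$ change the matrix in operator norm by at most $\sum_ne^{-n^2/2\sigma^2}(e^{\epsilon n^2/2}-1)$, which is less than $c_\sigma$ for small $\epsilon$. The moment theorem therefore applies, and the substitution $t=e^{\xi/\sigma^2}$ gives a positive measure satisfying Eq.~(\ref{eq:mix}).

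This measure gives each interval $[u,u+1]$ mass at most $e^{1/2\sigma^2}\max w$, and its translates by $q\Z$ also satisfy Eq.~(\ref{eq:mix}). The averages of its first $n$ translates have a vague subsequential limit, which is periodic. The uniform mass bound lets us pass to the limit in Eq.~(\ref{eq:mix}).
\end{proof}

\begin{proof}[Proof of the bound on $\tau$ in Theorem~\ref{thm:main}(a)]
Fix $\sigma=\sigma_0$, take $\epsilon$ from Lemma~\ref{lem:mix}, and set $c_0=\epsilon/4\pi^2$. The lemma applies to $w(u)=e^{\beta\cos(2\pi u/q)}$. Representing spins by $0,\dots,q-1$, we get
\[
\mu(s)\propto\int_{\R^E}e^{-|\nabla s-\xi'|^2/2\sigma^2}\lambda^{\otimes E}(d\xi').
\]
The measure $\lambda^{\otimes E}$ is invariant under the discrete group $q\nabla\Z^\Lambda$. Write $\xi'=\xi-q\nabla n$, with $\xi$ in a fundamental domain of this group and $n\in\Z^\Lambda/\Z\one$. As $s$ and $n$ vary, $h=s+qn$ runs once over $\Z^\Lambda/q\Z\one$. Thus $\mu$ is a mixture, over $\xi$, of the laws of $h\bmod q$ under $\pi_\xi$.

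Each $\pi_\xi$ is invariant under $h\mapsto h+\one$. A charged $f$ therefore has mean zero in \emph{every} component of the mixture. Apply Eq.~(\ref{eq:height}) with $g_x=P_xf$ and average over $\xi$. This gives $\|f\|^2\le Cq^2L^2\mathcal D(f)$, and Eq.~(\ref{eq:compare}) finishes the proof.
\end{proof}

The variable $\xi$ contains the vortices. Because only charged observables matter, we never need to know how fast the vortices relax.

\medskip
\emph{Emergent symmetry --}
Place a real variable $\phi_e$ on each edge. Put $b_{x,e}=\xi_e$ if $x$ is the head of $e$, and $b_{x,e}=0$ if it is the tail. Give $(h,\phi)$ the weight
\[
\exp\Big(-\sigma^{-2}\sum_x\sum_{e\ni x}(h_x-\phi_e-b_{x,e})^2\Big),
\]
identifying $(h,\phi)$ with $(h+q\one,\phi+q\one)$. Integrating out $\phi$ returns $\pi_\xi$. Given $\phi$, the heights are independent, with weights
\begin{equation}
e^{-4(h_x-u_x)^2/\sigma^2},\qquad u_x=\tfrac14\sum_{e\ni x}(\phi_e+b_{x,e}). \label{eq:cond}
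\end{equation}
By Poisson summation, $\phi$ has density proportional to $e^{-G}$ on the cylinder $\R^E/q\Z\one$, where
\begin{equation}
G=N_0+\sum_xU_{0,x},\qquad
N_0=\frac1{\sigma^2}\sum_x\sum_{e\ni x}(\phi_e+b_{x,e}-u_x)^2,\qquad
U_{0,x}=-\log\sum_{n\in\Z}e^{-\pi^2\sigma^2n^2/4+2\pi inu_x}. \label{eq:G}
\end{equation}

Call a function \emph{neutral} if it is invariant under $\phi\mapsto\phi+t\one$ for all real $t$. The term $N_0$ is neutral. Writing $\partial_v$ for the derivative in the direction $v$, we have
\[
\partial_v^2N_0=\frac{Q(v)}{2\sigma^2},\qquad Q(v)=\sum_{\{e,e'\}}(v_e-v_{e'})^2,
\]
where the sum is over pairs of edges that share a site. The terms $U_{0,x}$ break the continuous symmetry down to integer shifts. Each is small, but there are $L^2$ of them.

These terms can be transformed away. For an orientation-preserving diffeomorphism $\Phi$, put $\Phi^*G=G\circ\Phi-\log\det D\Phi$, so that $\Phi$ carries $e^{-\Phi^*G}d\phi$ to $e^{-G}d\phi$. Identify edges with their midpoints, and let $B(x,r)$ be the set of edges at distance at most $r$ from a point $x$.

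\begin{proposition}\label{prop:map}
There is an absolute constant $\sigma_0$ such that, for $\sigma\ge\sigma_0$ and all $L$ and $\xi$, some smooth diffeomorphism $\Phi$ of $\R^E$ satisfies $\Phi(\phi+\one)=\Phi(\phi)+\one$ and the following.
\begin{enumerate}
\item[(i)] $\Phi^*G=N+U$, where $|U|\le L^{-4}$, $N$ is neutral, and $Q(v)/4\sigma^2\le\partial_v^2N\le Q(v)/\sigma^2$ everywhere, for all $v\in\R^E$.
\item[(ii)] $\Phi$ is $2$-Lipschitz in the Euclidean norm.
\item[(iii)] If $\phi$ and $\phi'$ agree on $B(e,r)$ with $r\ge1$, then $|\Phi(\phi)_e-\Phi(\phi')_e|\le C/r$.
\end{enumerate}
\end{proposition}

We first draw the consequences. Let $\nu$ be the probability measure proportional to $e^{-N}$ on the cylinder.

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Since $N$ is neutral, $\nu$ is the product of the uniform measure on a circle of length $\sqrt2\,qL$ and a measure on $\one^\perp$. On $\one^\perp$, the discrete Poincar\'e inequality gives $Q(v)\ge c|v|^2/L^2$. By (i) and the Brascamp--Lieb inequality~\cite{BL}, the second factor has Poincar\'e constant at most $C\sigma^2L^2$. The circle has constant at most $Cq^2L^2$, and the product has the larger of the two. Adding $U$ multiplies the constant by at most $e^2$, and applying $\Phi$ multiplies it by at most $4$. Hence, under the law of $\phi$,
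\begin{equation}
\Var(F)\le C_\sigma q^2L^2\,\E|DF|^2. \label{eq:PI}
\end{equation}

It suffices to treat real $f$. Take $F=\E[f\mid\phi]$. By Eq.~(\ref{eq:cond}), $\partial F/\partial u_x=8\sigma^{-2}\operatorname{Cov}(f,h_x\mid\phi)$. Given $\phi$, the centered heights are orthogonal and have variance at most $C_\sigma$. Bessel's inequality therefore gives $|DF|^2\le C_\sigma\Var(f\mid\phi)$. With Eq.~(\ref{eq:PI}),
\[
\Var(f)=\E\Var(f\mid\phi)+\Var(F)\le C_\sigma q^2L^2\,\E\Var(f\mid\phi).
\]
Finally, the Efron--Stein inequality for the product measure (\ref{eq:cond}) gives $\Var(f\mid\phi)\le\sum_x\E[\,|f-g_x|^2\mid\phi\,]$.
\end{proof}

\begin{proof}[Proof of the bound on $m$ in Theorem~\ref{thm:main}(a)]
We run the Mermin--Wagner argument in the new variables, with $\sigma=\sigma_0$. We may assume $r=L^{1/4}\ge2$. Let $x,y$ be sites with $d(x,y)>3r^2$. A logarithmic cutoff gives $\psi\in\R^E$ with $\psi=1$ on $B(x,r+1)$, $\psi=0$ outside $B(x,2r^2)$, and $Q(\psi)\le C/\log r$. Since $\nu(\partial_\psi N)=0$, property (i) bounds the relative entropy between $\nu$ and its translate by $\psi$ by $C/\log r$. By Pinsker's inequality, their total variation distance is at most $C/\sqrt{\log r}$.

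Let $g(\phi)=\E[e^{2\pi i(h_x-h_y)/q}\mid\phi]$. It has the form $\chi(u_x)\overline{\chi(u_y)}$, with $|\chi|\le1$, $|\chi'|\le C$ and $\chi(u+1)=e^{2\pi i/q}\chi(u)$. The field $\phi+\psi$ agrees with $\phi+\one$ near $x$ and with $\phi$ near $y$. So (iii) gives
\[
g(\Phi(\phi+\psi))=e^{2\pi i/q}g(\Phi(\phi))+O(1/r).
\]
Averaging over $\nu$ yields $|\nu(g\circ\Phi)|\le Cq/\sqrt{\log L}$, and restoring $U$ changes this expectation by $O(L^{-4})$. The bound is uniform in $\xi$, so it holds for $\mu(e^{i(\theta_x-\theta_y)})$. The pairs with $d(x,y)\le3r^2$ contribute only $O(1/L)$ to $\mu(m^2)$.
\end{proof}

\medskip
\emph{Change of variables --}
We now prove Proposition~\ref{prop:map}. The scheme is a normal-form iteration of Kolmogorov--Arnold--Moser type, similar in spirit to constructions of nearly conserved charges in quantum systems~\cite{ADHH}. It converges for the same physical reason as the expansion of Ref.~\cite{FS}: in two dimensions, a bump of unit height costs energy $O(\sigma^{-2})$ whatever its radius. No variable is integrated out. All estimates are uniform over real $\phi$, so large fields need no separate treatment.

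Set
\[
M=441,\qquad \ell=10M+7,\qquad r_k=\ell^k,\qquad
\delta_k=e^{-\sigma^2}\ell^{-4k},\qquad
\rho_k=\tfrac12+2^{-k-1},\qquad \eta_k=\frac{\rho_k-\rho_{k+1}}{2M}.
\]
Constants in this section are absolute, and $\sigma$ is chosen large at the end. In particular, we may assume $\delta_k\le\eta_k/4$ for all $k$.

Let $\Gamma_k$ be a maximal set of points of $(\R/L\Z)^2$ at mutual distances at least $r_k$, with $\Gamma_0=\Lambda$. Every point is within $r_k$ of $\Gamma_k$, and a ball of radius $r$ contains at most $(2r/r_k+1)^2$ points of $\Gamma_k$. On $\mathbb C^E$, define
\[
\|v\|_k=\max\Big\{\max_e|v_e|,\ r_k\max_{e\ne e'}\frac{|v_e-v_{e'}|}{d(e,e')}\Big\},\qquad
\tube_k(\rho)=\{\phi:\|\operatorname{Im}\phi\|_k<\rho\}.
\]
These tubes are open and convex, and they shrink as $k$ grows.

A function on a tube is \emph{admissible} if it is holomorphic, real on $\R^E$, and invariant under $\phi\mapsto\phi+\one$. It is \emph{supported} in a set of edges if it depends only on those coordinates. Its Fourier modes and its neutral part are
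\[
U^{(n)}(\phi)=\int_0^1U(\phi+t\one)e^{-2\pi int}dt,\qquad \bar U=U^{(0)}.
\]

We construct diffeomorphisms $\Phi_k$, commuting with the shift by $\one$, such that
\begin{equation}
\Phi_k^*G=N_k+\sum_{x\in\Gamma_k}U_{k,x},\qquad
N_k=N_0+\sum_{j<k}\sum_{x\in\Gamma_j}\bar U_{j,x}. \label{eq:ind}
\end{equation}
The induction hypothesis is that, for $j\le k$, each $U_{j,x}$ is admissible on $\tube_j(\rho_j)$, is bounded there by $\delta_j$, and is supported in $B(x,2r_j)$. For $k=0$, take $\Phi_0$ to be the identity. The hypothesis then follows from Eq.~(\ref{eq:G}) for large $\sigma$, because $|\operatorname{Im}u_x|<1$ on $\tube_0(1)$ and $\pi^2/4>1$.

\smallskip
\emph{Step 1: the stiffness stays small.}
For real $v$, let $\omega_{j,x}(v)$ be $r_j$ times the Lipschitz constant of $v$ on $B(x,2r_j)$. On this ball, $v$ differs by a constant from a vector $\tilde v$ with $\|\tilde v\|_j\le4\omega_{j,x}(v)$. To obtain $\tilde v$, subtract one value of $v$, extend with the same Lipschitz constant, and truncate. Since $\bar U_{j,x}$ is neutral and supported in the ball, its derivatives along $v$ and $\tilde v$ agree. Cauchy's estimate gives, for real $v,v'$,
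\begin{equation}
|\partial_v\partial_{v'}\bar U_{j,x}|\le C4^j\delta_j\,\omega_{j,x}(v)\,\omega_{j,x}(v')
\qquad\text{on }\tube_j(\rho_{j+1}). \label{eq:neutral}
\end{equation}
The term of $N_0$ at a site $x$ obeys the same bound with $j=0$ and with $\sigma^{-2}$ in place of $\delta_0$.

Let $\psi$ be real, vanish outside a ball of radius $3r_k$, and satisfy $\|\psi\|_k\le1$. At most $C(r_k/r_j)^2$ terms of generation $j$ meet this ball. For each of them, $\omega_{j,x}(\psi)\,\omega_{j,x}(v)\le(r_j/r_k)^2\|v\|_k$. The two powers cancel, and this is where two dimensions are essential. Summing over $j<k$ gives
\begin{equation}
|\partial_v\partial_\psi N_k|\le\kappa\|v\|_k\quad\text{on }\tube_k(\rho_k),\qquad \kappa=C\sigma^{-2}\le1, \label{eq:kappa}
\end{equation}
with $\kappa$ independent of $k$.

\smallskip
\emph{Step 2: the linearized equation.}
In this step and the next we drop the index $k$. For $x\in\Gamma$, define
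\[
\psi_x(e)=\min\{1,\max\{0,3-d(e,x)/r\}\},\qquad Y_x=\partial_{\psi_x}N.
\]
The bump $\psi_x$ equals one on $B(x,2r)$, vanishes outside $B(x,3r)$, and has $\|\psi_x\|_k\le1$. Every term of $N$ has support of diameter at most $4r$, so $Y_x$ is supported in $B(x,7r)$. The real part of $Y_x$ is unbounded. However, $Y_x$ is real on $\R^E$, so Eq.~(\ref{eq:kappa}) gives $|\operatorname{Im}Y_x|\le1$ on $\tube(\rho)$. Thus $|2\pi in-Y_x|\ge5|n|$ for $n\ne0$, and we can set
\begin{equation}
X_x=\sum_{n\ne0}\frac{U_x^{(n)}}{2\pi in-Y_x}.
\end{equation}
By Parseval's identity and the Cauchy--Schwarz inequality, the series converges uniformly on $\tube(\rho)$, and $|X_x|\le\delta$. The function $X_x$ is admissible and supported in $B(x,7r)$.

Because $\psi_x=1$ on the support of $U_x$, we have $\partial_{\psi_x}U_x^{(n)}=2\pi inU_x^{(n)}$. Therefore
\begin{equation}
\partial_{\psi_x}X_x-Y_xX_x=U_x-\bar U_x
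+(\partial_{\psi_x}^2N)\sum_{n\ne0}\frac{U_x^{(n)}}{(2\pi in-Y_x)^2}. \label{eq:hom}
\end{equation}
The last term is bounded by $\kappa\delta$. Cauchy's estimate also gives $|\partial_{\psi_x}X_x|\le\delta/\eta\le1/4$ on $\tube(\rho-\eta)$.

\smallskip
\emph{Step 3: the nonlinear map.}
Color $\Gamma$ greedily with $M=21^2$ colors, so that points of the same color are more than $10r$ apart. For each color $a=1,\dots,M$, put
\[
\Psi_a(\phi)=\phi+\sum_{x\text{ of color }a}X_x(\phi)\psi_x.
\]
Bumps of one color are more than $4r$ apart, so $\|\Psi_a(\phi)-\phi\|_k\le\delta$ on $\tube(\rho)$. The map has range $10r$, meaning that $\Psi_a(\phi)_e$ is supported in $B(e,10r)$.

Moving along $\psi_{x'}$ does not affect $X_x$ when $x'\ne x$ has the same color. Hence $\Psi_a$ is the composition of the maps $\phi\mapsto\phi+X_x(\phi)\psi_x$. Each of these sends every real line in the direction $\psi_x$ onto itself, with derivative at least $3/4$. So $\Psi_a$ is a diffeomorphism of $\R^E$ with Jacobian $\prod_x(1+\partial_{\psi_x}X_x)$. It commutes with the shift by $\one$.

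No term of $N$ meets two bumps of the same color. Consequently
\[
\Psi_a^*N=N+\sum_{x\text{ of color }a}W_x,\qquad
W_x=N(\phi+X_x\psi_x)-N(\phi)-\log(1+\partial_{\psi_x}X_x).
\]
The function $W_x$ is admissible on $\tube(\rho-\eta)$ and supported in $B(x,7r)$. By Taylor's formula and Eq.~(\ref{eq:kappa}), it differs from $Y_xX_x-\partial_{\psi_x}X_x$ by at most $\kappa\delta^2+\delta^2/\eta^2$. Equation~(\ref{eq:hom}) then gives the cancellation we need:
\begin{equation}
|W_x+U_x-\bar U_x|\le2\kappa\delta+\delta^2/\eta^2. \label{eq:cancel}
\end{equation}

Now apply the colors in turn. Put $V_x^0=U_x$ and
\[
V_x^a=\begin{cases}V_x^{a-1}\circ\Psi_a+W_x&\text{if $x$ has color $a$},\\
V_x^{a-1}\circ\Psi_a&\text{otherwise}.\end{cases}
\]
By induction on $a$,
\[
(\Psi_1\circ\cdots\circ\Psi_a)^*\Big(N+\sum_xU_x\Big)=N+\sum_xV_x^a.
\]
Moreover, $V_x^a$ is admissible on $\tube(\rho-2a\eta)$, is bounded there by $C\delta$, and is supported in $B(x,(7+10a)r)$. For $\phi$ in this tube, the function $\zeta\mapsto V_x^{a-1}(\phi+\zeta(\Psi_a(\phi)-\phi))$ is holomorphic and bounded by $C\delta$ on the disc $|\zeta|<2\eta/\delta$. The Schwarz lemma gives $|V_x^{a-1}\circ\Psi_a-V_x^{a-1}|\le C\delta^2/\eta$. Summing over $a$ and using Eq.~(\ref{eq:cancel}), we obtain, with indices restored,
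\begin{equation}
|V_x^M-\bar U_{k,x}|\le C(\kappa+\delta_k/\eta_k^2)\,\delta_k\le C\sigma^{-2}\delta_k
\qquad\text{on }\tube_k(\rho_{k+1})\supset\tube_{k+1}(\rho_{k+1}). \label{eq:gain}
\end{equation}

\smallskip
\emph{Step 4: the next scale.}
Put $\Phi_{k+1}=\Phi_k\circ\Psi_1\circ\cdots\circ\Psi_M$. Assign each $x\in\Gamma_k$ to a nearest point $x'\in\Gamma_{k+1}$. Let $U_{k+1,x'}$ be the sum of $V_x^M-\bar U_{k,x}$ over the points assigned to $x'$. Then Eq.~(\ref{eq:ind}) holds at level $k+1$.

Each summand is supported in $B(x,r_{k+1})\subset B(x',2r_{k+1})$, and there are at most $(2\ell+1)^2$ summands. By Eq.~(\ref{eq:gain}),
\[
|U_{k+1,x'}|\le C(2\ell+1)^2\sigma^{-2}\delta_k\le\ell^{-4}\delta_k=\delta_{k+1}
\]
once $\sigma$ exceeds an absolute constant. This closes the induction.

\smallskip
\emph{Step 5: conclusion.}
Stop at the first $K$ with $r_K>L$, and take $\Phi=\Phi_K$ and $N=N_K$. The set $\Gamma_K$ is a single point, so the remainder in Eq.~(\ref{eq:ind}) is at most $\delta_K\le L^{-4}$.

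Any two edges $e,e'$ are joined by a chain of at most $Cd(e,e')$ adjacent edges. Hence $\omega_{j,x}(v)^2$ is at most $Cr_j^2$ times the part of $Q(v)$ located within distance $Cr_j$ of $x$. It follows that $\sum_{x\in\Gamma_j}\omega_{j,x}(v)^2\le Cr_j^2Q(v)$. By Eq.~(\ref{eq:neutral}),
\[
|\partial_v^2(N-N_0)|\le C\sum_j4^j\delta_jr_j^2\,Q(v)\le Ce^{-\sigma^2}Q(v)\le Q(v)/4\sigma^2.
\]
This proves (i).

For (ii), consider a map $\Psi_a$ at scale $k$, at a real point. Given real $v$, let $v^x$ equal $v$ on $B(x,7r_k)$ and zero elsewhere. Then $\|v^x\|_k\le4r_k|v^x|$, so Cauchy's estimate gives $|\partial_vX_x|\le C\delta_kr_k|v^x|$. The bumps of one color are disjoint, $|\psi_x|\le Cr_k$, and $\sum_x|v^x|^2\le C|v|^2$. Therefore $|D\Psi_a\,v-v|\le C\delta_kr_k^2|v|$. Every $\Phi_k$ thus has Lipschitz constant at most $\prod_j(1+C\delta_jr_j^2)^M\le2$.

For (iii), we may assume $r\le L$. Choose $k$ with $r_k\le r<r_{k+1}$, and write $\Phi=\Phi_k\circ\Phi'$. The map $\Phi'$ moves each coordinate by at most $M\sum_{j\ge k}\delta_j\le C\delta_k$. So the restrictions of $\Phi'(\phi)$ and $\Phi'(\phi')$ to $B(e,r_k)$ are at Euclidean distance at most $Cr_k\delta_k$. The map $\Phi_k$ is $2$-Lipschitz and has range at most $10M\sum_{j<k}r_j\le r_k$. Hence $|\Phi(\phi)_e-\Phi(\phi')_e|\le Cr_k\delta_k\le C/r$. This completes the proof of Proposition~\ref{prop:map}. \hfill$\square$

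\medskip
\emph{Lower bounds --}
Part (b) is the argument of Refs.~\cite{GH,MSW}, applied to the charged observables. Part (c) is a standard Peierls estimate, as in Ref.~\cite{Thomas}. They show that (a) is sharp in its exponent and in the order of its temperature threshold.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\gamma$ be the minimum of $\mathcal D(f)/\|f\|^2$ over charged $f$. Testing with $e^{i\theta_0}$ gives $\gamma\le1$, and Eq.~(\ref{eq:compare}) gives $\tau\ge e^{-8\beta}/\gamma$. We may thus assume that $n=\lfloor L/3\rfloor$ is large.

Consider the XY model in $[-n,n]^2$ with free boundary conditions. If its correlations between the origin and the $8n$ boundary sites summed to less than one, the Lieb--Rivasseau inequality~\cite{LR} would imply exponential decay, contradicting $\beta\ge\beta_{KT}$. By Ginibre's inequality~\cite{Ginibre}, these correlations only increase when we add the remaining edges of the torus and a weight $\prod_xe^{J\cos q\theta_x}$ with $J\ge0$. Letting $J\to\infty$ produces the clock model. Hence, for some $y$ with $d(0,y)=n$,
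\[
\langle g,f\rangle\ge\frac1{8n},\qquad f=e^{i\theta_0},\quad g=e^{i\theta_y}.
\]

The projections $P_x$ preserve the charged subspace, and they commute at nonadjacent sites. Let $A$ be the product of all of them, arranged in five layers of mutually nonadjacent sites. For projections that each fail to commute with at most four others, the detectability lemma~\cite{AAV} states that $\|AF\|^2+\mathcal D(AF)/16\le\|F\|^2$ for every $F$. The spectrum of $A^*A$ on the charged subspace therefore lies in $[0,1-\gamma/17]$.

One layer enlarges the support of a function by distance at most one. If the function does not depend on $s_y$, then $P_y$ can be omitted from the layer. The other projections fix $g$, so the inner product with $g$ is unchanged. It follows that $\langle g,p(A^*A)f\rangle=\langle g,f\rangle$ for every polynomial $p$ of degree at most $n/10$ with $p(1)=1$. A rescaled Chebyshev polynomial of this kind satisfies $|p|\le2e^{-cn\sqrt\gamma}$ on $[0,1-\gamma/17]$. Thus $1/(8n)\le2e^{-cn\sqrt\gamma}$, which gives $\gamma\le C(\log L)^2/L^2$.
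\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Normalize the edge weight $w$ on $\Z_q$ by $w(0)=1$. For large $C_0$, we have $\sum_{u\ne0}w(u)\le2\sum_{u\ge1}e^{-8\beta u^2/q^2}\le1/11$. So the Fourier transform of $w$ is at least $10/11$, while that of $w\,1_{u\ne0}$ is at most $1/11$ in modulus. Expand the partition function in characters, as a sum over divergence-free $\Z_q$ flows, and compare term by term. This shows that the spins disagree across all of $k$ given edges with probability at most $10^{-k}$.

Call a configuration good if it has no self-avoiding dual path of $L/3$ or more disagreeing edges. By path counting, it is good with probability at least $1-e^{-cL}$ for large $L$. Put $f=e^{2\pi ij/q}$ if paths of spin $j$ cross the square $[0,L)^2$ both horizontally and vertically, and $f=0$ if there is no such $j$. Horizontal and vertical crossings must meet, so $j$ is unique and $f$ is charged.

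By planar duality, a good configuration has both crossings even after any one site is deleted. On good configurations, therefore, $|f|=1$ and no single update changes $f$. Hence $\|f\|^2\ge1/2$ and $\mathcal E(f)\le2L^2e^{-cL}$.
\end{proof}

\medskip
\emph{Time scales --}
Let $\beta\le c_0q^2$. The magnetization vector $\sum_xe^{i\theta_x}$ is charged, so its normalized autocorrelation in equilibrium is at most $e^{-t/\tau}$. It therefore decorrelates within time $O(L^2)$, the time scale of the precession proposed in Ref.~\cite{Yoshida}. Likewise, suppose a symbol is stored by conditioning the Gibbs state on an event of probability $p$, such as the magnetization pointing into a given sector. The argument for Eq.~(\ref{eq:TV}) bounds the distance from the rotation average by $p^{-1/2}e^{-t/\tau}$. For fixed $p$, the symbol is lost in time $O(L^2)$.

The simulations of Ref.~\cite{Yoshida} instead start with all spins equal to $0$ and wait until this value loses its lead. By Eq.~(\ref{eq:TV}), at time $t=C_{q,\beta}L^4$ the law from \emph{any} initial state is within $1/4$ of a rotation-invariant law. At that time, $0$ is the unique most frequent value with probability at most $1/q+1/4\le3/4$. By the Markov property, the mean time until $0$ ceases to be the unique most frequent value is at most $4t$. This waiting time is thus polynomial as well, although for it we obtain the exponent $4$ rather than the observed $2$.

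\medskip
\emph{Discussion --}
For large $q$, we have established
\begin{equation}
\begin{split}
T\le\frac1{C_0q^2}\quad&\Rightarrow\quad\tau\ge e^{cL},\\
\frac1{c_0q^2}\le T\le\frac1{\beta_{KT}}\quad&\Rightarrow\quad\tau=L^{2+o(1)}\ \text{ and }\ \mu(m^2)\to0.
\end{split}
\end{equation}
The energy barrier is the same in both regimes. This confirms the violation of the Arrhenius law, the threshold of order $q^{-2}$, and the diffusive exponent proposed in Ref.~\cite{Yoshida}. One part of that proposal needs correcting. In our window the system is not magnetically ordered as $L\to\infty$, in agreement with Refs.~\cite{JKKN,FS}. It avoids the barrier by rotating continuously in the variables of Proposition~\ref{prop:map}.

The upper bound uses the cosine only through its second differences. It therefore holds for any nearest-neighbor interaction $\sum_{xy}V_{xy}(s_y-s_x)$ on $\Z_q$ for which the second differences of each $\beta V_{xy}$ lie in $[-\epsilon,\epsilon]$. The potentials need not be even, ferromagnetic or translation invariant. Within this class, neither disorder nor frustration can raise the memory time above $O(L^2)$.

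Several questions remain. Our constant $c_0$ is very small, so the window does not cover the simulated values $5\le q\le12$. We expect that the logarithm in the lower bound can be removed. Finally, Theorem~\ref{thm:main} does not bound the relaxation of rotation-invariant observables. That would require control of the motion of vortices, and the corresponding problem is open for the XY model as well~\cite{COS}.

\end{document}
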